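\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cL}{\mathcal L}

\title{Splitting Edge Connectivity with Polylogarithmic Loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The splitting hypothesis of Bang-Jensen and Yeo asserts that the edges of a $k$-edge-connected graph can be divided between two spanning subgraphs of edge connectivity $k/2-O(1)$. The best bound in the literature, derived from the recent proof of the strong thin tree conjecture, is $k/3-o(k)$.

We prove the hypothesis with $O(\log^4k)$ in place of $O(1)$. More generally, for all $a\le b$, edge connectivity $a+b+O(\log^5 2a)$ suffices to split a graph into an $a$-edge-connected and a $b$-edge-connected spanning subgraph. The main step is a two-coloring that halves every cut of size $O(k)$ up to an additive error of $O(\log^4k)$, however many vertices the graph has. For that statement an error of $\Omega(\log k)$ is unavoidable. We construct the coloring along a laminar family, in which the edges at each level cancel the errors made at the levels above.
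\end{abstract}

\section{Introduction}

For positive integers $a$ and $b$, let $f(a,b)$ be the least $k$ such that the edges of every $k$-edge-connected graph can be partitioned into an $a$-edge-connected and a $b$-edge-connected spanning subgraph. Clearly $f(a,b)\ge a+b$, and packing spanning trees \cite{NW61} gives $f(a,b)\le 2(a+b)$. The \emph{splitting hypothesis} of Bang-Jensen and Yeo \cite{BJY04} is that $f(a,a)\le 2a+O(1)$. DeVos \cite{DeV07} conjectured that $f(a,b)\le a+b+2$ for all $a$ and $b$.

The case $a=1$ is Pritchard's problem of deleting a spanning tree with little loss of connectivity \cite{Pri11}. It was one motivation for the work of Klein, Olver and Yeoh \cite{KOY26a} on trees that are thin for near minimum cuts. OpenAI has since proved the strong thin tree conjecture \cite{Ope26}, which yields $f(a,b)\le b+O(a)$. This settles the case of bounded $a$, but it loses a constant factor when $a$ and $b$ are comparable. In that regime, Klein, Olver and Yeoh \cite{KOY26b} observed that the methods of \cite{Ope26} give $f(a,a)\le 3a+o(a)$, and they left the splitting hypothesis open.

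We show that edge connectivity can be divided in any proportion, at a cost that is polylogarithmic in the smaller share.

\begin{theorem}\label{thm:main}
For all integers $1\le a\le b$,
\[ f(a,b)\le a+b+O(\log^5 2a)\qquad\text{and}\qquad f(a,a)\le 2a+O(\log^4 2a). \]
\end{theorem}

By induction, edge connectivity $\sum_i\bigl(a_i+O(\log^52a_i)\bigr)$ suffices to partition a graph into spanning subgraphs of edge connectivities at least $a_1,\dots,a_r$, for any number $r$ of parts. The proof is existential. We do not obtain a constant loss, so the hypothesis in its original form remains open.

Behind Theorem~\ref{thm:main} is a discrepancy bound for approximate minimum cuts. A \emph{coloring} is a map $\chi:E\to\{-1,1\}$, and we write $\chi(F)=\sum_{e\in F}\chi(e)$.

\begin{theorem}\label{thm:disc}
For $k\ge2$, every $k$-edge-connected graph has a coloring $\chi$ such that every cut satisfies
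\[ |\chi(\delta(S))|=O(\alpha^7\log^4k),\qquad\text{where }\alpha=|\delta(S)|/k. \]
\end{theorem}

It is essential that small cuts receive a better relative guarantee than large ones. Every coloring of the complete graph on $k+1$ vertices has a cut of discrepancy $\Omega(k^{3/2})$, by \cite{ES72}. A relative error that holds uniformly for all cuts is therefore $\Omega(k^{-1/2})$, and it cannot by itself bring the loss in Theorem~\ref{thm:main} below $\sqrt k$.

Some power of $\log k$ is needed in Theorem~\ref{thm:disc}, even for near minimum cuts. Let $q=\lfloor\sqrt k\rfloor$. There is a permutation $\pi$ of $\{1,\dots,q\}$ such that every coloring of the points $(i,\pi(i))$ has discrepancy $\Omega(\log q)$ on some axis-parallel rectangle \cite{Bec81}. Take the cycle $u_1,\dots,u_q,x,v_1,\dots,v_q,y$ with every edge repeated $\lceil k/2\rceil$ times, and add the edges $u_iv_{\pi(i)}$. Every arc of the cycle is a cut of size $k+O(\sqrt k)$. A rectangle corresponds to the set $F$ of edges between two arcs $I$ and $I'$. If $J$ is an arc filling one of the gaps between them, then
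\[ 2\chi(F)=\chi(\delta(I\cup J))+\chi(\delta(J\cup I'))-\chi(\delta(J))-\chi(\delta(I\cup J\cup I')). \]
So some arc has discrepancy $\Omega(\log k)$.

\subsection{Our Approach}

We first use thin trees to reserve a few edges for each color and to order the vertices along a path. The reserve contributes $O(\log^4k)$ edges to a cut of size $O(k)$, and it already takes care of every cut that crosses the path many times. A cut of size $\alpha k$ crosses the path only $O(\alpha)$ times. If we regard each remaining edge as the point in the plane given by its two ends, then a cut becomes a union of a few rectangles. Known bounds for rectangles now give an error polylogarithmic in the number of edges. The difficulty is to remove this dependence on the size of the graph.

Balancing the edges locally is not enough, as an example of Pach, Tardos and T\'oth \cite{PTT07} shows. Arrange edges in a complete $q$-ary tree, so that the children of an edge span disjoint subpaths of the subpath spanned by their parent. A prefix of the path cuts at most one edge of each depth. If every set of siblings contains both colors, then following positive edges down the tree leads to a prefix on which all cut edges below the root are positive. A good coloring instead alternates with the depth, so that each level cancels the previous one.

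We find a similar system of levels in an arbitrary graph. We build a laminar family and assign each edge to the smallest member that contains it. Consider a cut of size $\mathrm{poly}(k)$ that crosses the path $j$ times. At $O(j)$ exceptional members of the family, its edges lie in $O(j)$ sets of size $\mathrm{poly}(k)$, which we call windows and balance locally. At every other member, its edges are those of a cut from a fixed chain. We color each level so that its errors along the chain all have one sign, and we choose that sign to oppose the error inherited from above.

Larger cuts need only $2k$ edges of each color. For these we build further windows at a sequence of growing scales, and show that one of them contains many edges of the cut.

\subsection{Related Work}

Klein and Olver \cite{KO23} constructed trees that are thin for a given laminar family. Klein, Olver and Yeoh \cite{KOY26a} used the polygon representation to cover every cut of size less than $\frac{41}{40}k$ by eight cuts of one laminar family. The aim of describing all small cuts through a single laminar family comes from their work, although our family is different and is not limited to near minimum cuts. In \cite{KOY26b} they reserve spanning trees, as we do, to prove that for every $\varepsilon>0$ there is a $\gamma>0$ with $f(\lfloor(1-\varepsilon)k\rfloor,\lfloor\gamma k\rfloor)\le k$. Hershkowitz, Klein and Zenklusen \cite{HKZ24} round a fractional $k$-edge-connected subgraph with a constant additive loss, but give no guarantee for the complement.

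We adapt several known techniques. Splitting a set until its boundary is unbreakable, and keeping one representative cut for each boundary pattern, are ideas from parameterized algorithms \cite{KT11,CLPPS19}. Our treatment of rectangles is due to Beck \cite{Bec81}. Our local coloring lemma combines the argument of Beck and Fiala \cite{BF81} with a potential function of the kind used in \cite{LRR17,BLV22}.

\section{Preliminaries}

Graphs are finite loopless multigraphs with at least two vertices. For $S\subseteq V$, the set of edges with exactly one end in $S$ is $\delta(S)$. An edge \emph{lies in} a vertex set if both its ends do. A set $S$ \emph{splits} $Z$ if $Z\cap S$ and $Z\setminus S$ are both nonempty. We write $\log$ for $\log_2$, and all implied constants are absolute.

\subsection{Thin Trees and the Vertex Order}

An edge set is \emph{$\gamma$-thin} if it contains at most a $\gamma$ fraction of every cut. The following is the only external result used in the proofs of our two theorems.

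\begin{theorem}[\cite{Ope26}]\label{thm:thin}
There is a positive integer $c_0$ such that every $k$-edge-connected graph has a $(c_0/k)$-thin spanning tree.
\end{theorem}

Given a linear order on $V$, a \emph{transition} of $S$ is a pair of consecutive vertices exactly one of which is in $S$. A \emph{run} of $S$ is a maximal interval of the order that $S$ does not split. The next two lemmas are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:reserve}
There is a constant $c_1$ with the following property. Let $s$ be a positive integer and let $G$ be $k$-edge-connected with $k\ge c_1s$. Then there are disjoint edge sets $Q_1,Q_2$ and a linear order on $V$ such that every set $S$ with $j$ transitions satisfies
\[ sj\le|Q_i\cap\delta(S)|\le\frac{c_1s}{k}|\delta(S)|\qquad(i=1,2). \]
\end{lemma}

\subsection{Local Colorings}

\begin{lemma}\label{lem:local}
Let $\mathcal W$ be a finite family of subsets of a finite set $E$, with repetitions allowed. Suppose that each $W\in\mathcal W$ comes with a number $\lambda_W\ge1$ and a probability distribution $\mu_W$ on the subsets of $W$, and that $\sum_{W\ni e}1/\lambda_W<1/6$ for every $e\in E$. Then there is a coloring $\chi$ of $E$ such that
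\[ |\chi(W)|\le2\lambda_W\qquad\text{and}\qquad|\chi(A)|\le\frac{|A|}2+\lambda_W\Bigl(2+\ln\frac2{\mu_W(A)}\Bigr) \]
for all $W\in\mathcal W$ and all $A$ in the support of $\mu_W$.
\end{lemma}

Suppose that a set of size $m$ carries two linear orders. A \emph{box} consists of the elements whose ranks in the two orders belong to two given intervals. The box is \emph{dyadic} if both intervals have the form $(p2^q,(p+1)2^q]$ with $2^q\le m$. Every element is in $O(\log^22m)$ dyadic boxes, and every box is a disjoint union of $O(\log^22m)$ dyadic boxes.

\subsection{Chord Graphs and Zones}

A \emph{chord graph} has vertex set $V=\{1,\dots,n\}$, the \emph{path edges} $\{i,i+1\}$, and further edges called \emph{chords}, which form a matching. It is connected and has maximum degree at most $3$. The transitions of $S$ are the path edges in $\delta(S)$. Only chords will be colored, and path edges count as zero in $\chi(\cdot)$.

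Let $\delta_Z(S)$ be the set of edges of $\delta(S)$ that lie in $Z$. Put $d(S)=|\delta(S)|$ and $d_Z(S)=|\delta_Z(S)|$. The set $T(Z)$ of \emph{terminals} of $Z$ consists of the vertices of $Z$ incident with $\delta(Z)$. The following notions depend on a positive integer parameter $K$.

\begin{definition}[Solid Sets and Zones]
A nonempty set $Z$ is \emph{solid} if every set $X$ that splits $Z$ and has $d_Z(X)\le3K$ has a transition lying in $Z$. A \emph{zone} is a solid set $Z$ with $d(Z)\le9K^2$.
\end{definition}

The set $V$ and all singletons are zones.

\begin{definition}[Located Cuts]
For $\emptyset\ne Y\subseteq Z$, a set $X$ is a \emph{$(Z,Y)$-cut} if $d_Z(X)\le K$ and every transition of $X$ that lies in $Z$ lies in $Y$.
\end{definition}

This property depends only on the bipartition of $Z$ induced by $X$. A $(Z,Y)$-cut is also a $(Z',Y')$-cut whenever $Y\subseteq Y'\subseteq Z'\subseteq Z$.

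\begin{lemma}\label{lem:noncross}
Let $Y_1,Y_2$ be disjoint solid subsets of a solid set $Z$, and let $X_i\subseteq Z$ be a $(Z,Y_i)$-cut for $i=1,2$. Then $X_1$ does not split $Y_2$, and $X_2$ does not split $Y_1$. If the sides are chosen so that $X_1\cap Y_2=X_2\cap Y_1=\emptyset$, then $X_1\cap X_2=\emptyset$.
\end{lemma}
\begin{proof}
The first statement follows from the solidity of $Y_1$ and $Y_2$. Let $U=X_1\cap X_2$. Then $U\ne Z$ and $d_Z(U)\le2K$. A transition of $U$ in $Z$ would be a transition of some $X_i$, so its end in $U$ would belong to $Y_i\cap X_{3-i}=\emptyset$. Since $Z$ is solid, $U$ is empty.
\end{proof}

\begin{lemma}\label{lem:extend}
Let $Z$ be solid. If two $(Z,Y)$-cuts agree on $T(Y)$, then they agree on $Z\setminus Y$. In particular, a $(Z,Y)$-cut that does not split $T(Y)$ does not split $(Z\setminus Y)\cup T(Y)$, and so does not split $T(Z)$.
\end{lemma}
\begin{proof}
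Let the cuts be $X$ and $X'$, and put $U=(X\triangle X')\cap(Z\setminus Y)$. The end outside $U$ of an edge of $\delta_Z(U)$ belongs to $Z\setminus Y$ or to $T(Y)$, so it is not in $X\triangle X'$. Hence $\delta_Z(U)\subseteq\delta_Z(X)\cup\delta_Z(X')$. No edge of $\delta_Z(U)$ lies in $Y$, so none is a path edge, and $U$ is empty by solidity. For the second statement, take $X'=\emptyset$ or $X'=V$.
\end{proof}

\section{Constructing the Coloring}

Most of the work goes into the following statement. We return to general graphs in Section~\ref{sec:full}.

\begin{theorem}\label{thm:chord}
Let $k$ be a sufficiently large integer. The chords of every chord graph have a coloring $\chi$ such that the following hold for every set $S$ with $j$ transitions, where $1\le j\le k$.
\begin{enumerate}[(a)]
\item If $d(S)\le k^{30}$, then $|\chi(\delta(S))|=O(j^7\log^4k)$.
\item If $d(S)\le k^{30}$, then $|\chi(\delta(S))|\le d(S)/2+O(j^2\log^4k)$.
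\item If $d(S)>k^{30}$, then $\delta(S)$ contains at least $2k$ chords of each color.
\end{enumerate}
\end{theorem}

Section~\ref{sec:rounds} explains how to subdivide one set, and Section~\ref{sec:alg} constructs $\chi$. We prove (a) and (b) in Section~\ref{sec:small}, and (c) in Section~\ref{sec:large}.

\subsection{Subdividing a Set}\label{sec:rounds}

In this subsection the parameter $K$ is arbitrary.

\begin{lemma}\label{lem:subdivide}
Let $\emptyset\ne Y\subsetneq V$ with $d(Y)\le B$. Then $Y$ can be partitioned into at most $B$ sets, called \emph{regions}, and each region $R$ can be partitioned into zones, so that $d(R)\le B$ and the following holds. Whenever $d_R(X)\le K$, one of $R\cap X$ and $R\setminus X$ meets at most $36K^3$ of the zones of $R$.
\end{lemma}
\begin{proof}
Start with the single region $Y$. Suppose that a region $R$ has a bipartition crossed by at most $K$ edges, in which each side is incident with more than $2K$ edges of $\delta(R)$. Replace $R$ by the two sides, and repeat. Each side has boundary larger than $2K$ and smaller than $d(R)$, and $\sum_R(d(R)-2K)$ does not increase. So we end with at most $B$ regions, each with boundary at most $B$. Now if $d_R(X)\le K$, then some $A\in\{R\cap X,R\setminus X\}$ has $d(A)\le3K$.

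Partition each region $R$ into as few \emph{pieces} as possible, where a piece must induce a connected subgraph and have boundary at most $3K$. Singletons qualify, so such a partition exists. We claim that a set $A\subseteq R$ with $d(A)\le3K$ meets at most $12K^2$ pieces.

As pieces are connected, $A$ splits at most $3K$ of them. Consider these pieces $P$ in turn. Since $d(A\setminus P)+d(P\setminus A)\le d(A)+d(P)$, we can replace either $A$ by $A\setminus P$ or $P$ by $P\setminus A$ without increasing its boundary. At the end, the union of the pieces that met the original set $A$ is partitioned into at most $3K+1$ sets with boundary at most $3K$. Each of these has at most $3K$ connected components, and every component qualifies as a piece. By minimality, $A$ met at most $3K(3K+1)\le12K^2$ pieces.

Finally we divide each piece into zones. While some part is not solid, split it along a bipartition crossed by at most $3K$ edges and by no path edge. A piece consists of at most $3K$ maximal intervals, and none of them is ever split. So we obtain at most $3K$ solid parts, each with boundary at most $3K+3K(3K-1)=9K^2$.
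\end{proof}

\begin{definition}[Rounds]
A \emph{round} on a set $Z$ with $|Z|\ge2$ starts from the partition $\{Z\}$ and makes one or more steps. A step chooses a current part, divides it into at least two nonempty sets, and replaces it by the zones obtained by applying Lemma~\ref{lem:subdivide} to each of them. The round has \emph{size $B$} if the lemma is applied at most $B$ times, always to a set with boundary at most $B$. The final parts are the \emph{children} of $Z$, and $M(Z)$ is the set of chords joining two different children.
\end{definition}

A round may create arbitrarily many children. The next lemma shows that small cuts nevertheless meet $M(Z)$ only locally.

\begin{lemma}\label{lem:windows}
Every round of size $B$ on $Z$ has a family of subsets of $M(Z)$, called \emph{windows}, with the following properties.
\begin{enumerate}[(i)]
\item Every window has size $(BK)^{O(1)}$, and every chord is in at most five windows. One \emph{special} window contains all chords of $M(Z)$ that leave a region of the round.
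\item If $d_Z(S)\le K$, then $\delta(S)\cap M(Z)$ is covered by at most $1+p+2q$ windows. Here $p$ counts the children that contain an end of a transition of $S$ lying in $Z$, and $q$ counts the runs of $S$ that are contained in $Z$ but in no child. If $S$ has $j$ transitions, this is at most $4j+3$ windows.
\item If $X_1\subseteq\dots\subseteq X_m$ and $d_Z(X_a)\le K$ for all $a$, then $\bigcup_a\delta(X_a)\cap M(Z)$ has size $(BK)^{O(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The round creates at most $B^2$ regions. Let the \emph{frame} be the union of their boundaries, which has at most $B^3$ edges. A part chosen in some step is a union of regions, so its boundary is in the frame. Hence every chord of $M(Z)$ outside the frame joins two children that are zones of the same region.

Call the ends of the chords of $M(Z)$ \emph{marks}. A child contains at most $9K^2$ marks. Put $D=36K^3\cdot9K^2$, and cut the sequence of marks into consecutive groups of $D$, the last possibly smaller. There are three kinds of windows.
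\begin{itemize}
\item For each child, take the chords of $M(Z)$ with an end in it.
\item For each group, take the chords of $M(Z)$ with an end in it.
\item The special window consists of the chords of $M(Z)$ that are in the frame, or that have an end separated by fewer than $D$ marks from a path edge of the frame.
\end{itemize}
Property (i) is immediate.

For (ii), let $e\in\delta(S)\cap M(Z)$ be outside the special window. Then $e$ joins two children that are zones of one region $R$. Let $A\in\{R\cap S,R\setminus S\}$ meet at most $36K^3$ zones of $R$, and let $v$ be the end of $e$ in $A$. Let $R^*$ be the union of those zones of $R$ that are children, and let $I$ be the maximal interval in $A\cap R^*$ containing $v$.

The interval $I$ contains at most $D$ marks, so no path edge leaving $I$ is in the frame. Since $\delta(R^*)$ is contained in the frame, every path edge leaving $I$ ends in $R^*\setminus A$. Thus $I$ is a run of $S$, and the one or two transitions at its ends lie in $Z$. If $I$ is contained in a child, then that child is counted by $p$ and its window contains $e$. Otherwise $I$ is counted by $q$, and its marks belong to at most two groups.

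For (iii), fix a region $R$. Among the sets $R\cap X_a$ that meet at most $36K^3$ zones of $R$, take the largest, if there is one. Do the same for the sets $R\setminus X_a$. Every chord of any $\delta(X_a)$ that joins two zones of $R$ leaves a zone met by one of these two sets. There are at most $2D$ such chords, so the union has size at most $B^3+2DB^2$.
\end{proof}

\subsection{Algorithm}\label{sec:alg}

Fix a chord graph and a large integer $k$. For $i\ge1$ put
\[ \theta_i=k^{10i},\qquad K_i=k^{10i+20}. \]
Unless stated otherwise, the parameter is $K=K_1=k^{30}$. We also use an integer $t=\Theta(\log^4k)$, whose value is fixed in Step~4.

\paragraph{Step 1: the laminar family.}
Starting from $V$, we apply the following lemma to every zone with at least two vertices and recurse on its children. The zones obtained form a laminar family $\cL$, and the sets $M(Z)$ for $Z\in\cL$ partition the chords.

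\begin{lemma}\label{lem:unique}
Every zone $Z$ with $|Z|\ge2$ has a round of size $K^{O(1)}$ such that, for each child $Y$, all $(Z,Y)$-cuts that split $T(Z)$ induce the same bipartition of $T(Z)$.
\end{lemma}
\begin{proof}
Call $Y\subseteq Z$ a \emph{junction} for a triple of terminals of $Z$ if every two of the three are separated by some $(Z,Y)$-cut. Two different nontrivial bipartitions together have at least three classes. It therefore suffices to ensure that no child is a junction for any triple.

Two disjoint zones $Y_1,Y_2$ cannot be junctions for the same triple. To see this, represent each $(Z,Y_i)$-cut by its side that misses $Y_{3-i}$. If $Y_i$ is a junction, then these sides together contain at least two of the three terminals. So some terminal would be in a side of each kind, contrary to Lemma~\ref{lem:noncross}.

In the first step, divide $Z$ into one vertex and the rest. Then consider the triples one at a time. If a current part $Y$ is a junction for the triple, choose an inclusion-minimal zone $Y^*\subseteq Y$ that is a junction for it. Since $Z$ is solid, a path edge lies in $Y^*$, and so $|Y^*|\ge2$. Pick $v\in Y^*$, and make a step that divides $Y$ into $\{v\}$, $Y^*\setminus\{v\}$ and, if it is nonempty, $Y\setminus Y^*$.

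After this step no part is a junction for the triple. For the parts inside $Y^*$ this follows from minimality, and all other parts are disjoint from $Y^*$. The property persists under later steps, because a superset of a junction is a junction. There are at most $(9K^2)^3$ triples, and Lemma~\ref{lem:subdivide} is applied only to sets with boundary at most $18K^2$.
\end{proof}

\paragraph{Step 2: traces and correctors.}
Let $Z\in\cL$ have parent $Z^-$, and let $Y$ be a grandchild of $Z$. If some $(Z^-,Y)$-cut splits $T(Z^-)$, fix such a cut $X_Y\subseteq Z^-$ and define the \emph{trace}
\[ \tau(Y)=\delta(X_Y)\cap M(Z). \]
If there is no such cut, or if $Z=V$, put $\tau(Y)=\emptyset$.

For fixed $Z$, the sets $X_Y$ are all $(Z^-,Z)$-cuts. By Lemma~\ref{lem:unique} we may choose their sides so that they have the same intersection with $T(Z^-)$. Any two of them then intersect, as do their complements in $Z^-$, so they are nested by Lemma~\ref{lem:noncross}. Their intersections with $Z$ form a chain $X_1\subseteq\dots\subseteq X_m$. Let $Y_1,\dots,Y_m$ be the corresponding grandchildren. Each $X_a$ is a $(Z,Y_a)$-cut, and it splits $Y_a$ because $Z^-$ is solid.

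Let the set $C(Z)\subseteq M(Z)$ of \emph{correctors} be inclusion-minimal subject to the first inequality in
\begin{equation}\label{eq:corr}
\min\{t,|\tau(Y_a)|\}\le|C(Z)\cap\tau(Y_a)|\le2t\qquad(a=1,\dots,m).
\end{equation}
The second inequality then holds as well. Indeed, each chord belongs to the traces with indices in an interval. If $\tau(Y_a)$ contained more than $2t$ correctors, we could keep $t$ of them whose intervals start earliest and $t$ whose intervals end latest, and delete any other one.

By minimality, every corrector belongs to a trace. By Lemma~\ref{lem:windows}(iii), the union of the traces has size $K^{O(1)}$.

\paragraph{Step 3: windows at larger scales.}
An \emph{instance} is a pair $(Y,F)$, where $F$ is a set of chords lying in $Y$, together with a family of windows contained in $F$. Every $Z\in\cL$ with $|Z|\ge2$ gives an instance of \emph{level~$1$}. In it, $F=M(Z)\setminus C(Z)$, the set $Y$ is $Z$ without the ends of the chords of $C(Z)$, and the windows are those of the round on $Z$ intersected with $F$.

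For the sake of large cuts, we \emph{refine} each instance $(Y,F)$ of level $i$, provided that the graph has more than $K_i/3$ edges. To do so, we build a new laminar family with root $Y$. On each member $Z'$ with $|Z'|\ge2$ we perform the following one-step round, with parameter $K_{i+1}$.
\begin{itemize}
\item Consider the sets $X\subseteq V$ with at most $k$ transitions and $d_{Z'}(X)\le K_i/3$. For each value $\pi$ of $X\cap T(Z')$ that occurs, fix one such set $X_\pi$.
\item Make a singleton of every end of an edge in $\bigcup_\pi\delta_{Z'}(X_\pi)$, and of one arbitrary vertex of $Z'$. Divide $Z'$ into these singletons and the set of remaining vertices, if any.
\end{itemize}
Write $M'(Z')$ for the set of chords joining different children in this round. Then $(Z',F\cap M'(Z'))$ is an instance of level $i+1$. Its windows are those of the round, intersected with $F$. By Lemma~\ref{lem:windows}(i), its special window contains $F\cap\delta_{Z'}(X_\pi)$ for every $\pi$.

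Every instance of level $i$ has $d(Y)\le K_i^{O(1)}$, since $Y$ is either the vertex set of an instance of level~$1$ or a zone for a parameter at most $K_i$. There are at most $2(|T(Z')|+1)^k$ values of $\pi$, so the round above has size $K_{i+1}^{O(k)}$. We discard empty windows. A window $W$ of level $i$ then has $\log2|W|=O(ik\log k)$, and at level~$1$ it has $\log2|W|=O(\log k)$. The sets $F$ of the instances of one level are disjoint, so each chord is in at most five windows of each level.

\paragraph{Step 4: the coloring.}
Fix $Z\in\cL$ with $|Z|\ge2$. We define a coloring $\chi_Z$ of $M(Z)$ by giving the value $1$ to the correctors and applying Lemma~\ref{lem:local} to $M(Z)\setminus C(Z)$. The family $\mathcal W$ consists of the following sets.
\begin{itemize}
\item Take every window $W$ of the instance given by $Z$ and of its iterated refinements, with $\lambda_W=100i^2$ at level $i$. Call a subset of $W$ \emph{$r$-simple} if it is obtained from $W\cap\delta(S)$, for some $S$ with at most $r$ transitions, by removing at most $r$ windows of the same instance. There are at most $2(2|W|)^r(5|W|+1)^r$ such subsets. The distribution $\mu_W$ picks $r\ge1$ with probability $2^{-r}$, and then a uniformly random $r$-simple subset.
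\item For every nonempty intersection of these windows of level~$1$, order its chords by left end and by right end, and take the dyadic boxes.
\item Order the chords of $\bigcup_a\tau(Y_a)\setminus C(Z)$ by the first and by the last index of a trace containing them, and take the dyadic boxes.
\end{itemize}
A chord belongs to at most $32$ of the doubly ordered sets, and each of them has size $K^{O(1)}$. So we can give every dyadic box an arbitrary $\mu_W$ and a value $\lambda_W=O(\log^2k)$ such that the boxes contribute at most $1/20$ to $\sum_{W\ni e}1/\lambda_W$. The windows contribute at most $\sum_i5/(100i^2)<1/10$, so the lemma applies.

Every box now has discrepancy $O(\log^4k)$, with a constant that does not depend on $t$. We fix $t$ to be this bound, rounded up. Thus
\begin{align}
|\chi_Z(A)|&\le t&&\text{for every box $A$ of the doubly ordered sets},\label{eq:box}\\
|\chi_Z(A)|&\le|A|/2+O(i^2r\log2|W|)&&\text{for every $r$-simple $A\subseteq W$, with $W$ of level $i$}.\label{eq:simple}
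\end{align}

The set $\tau(Y_a)\setminus C(Z)$ is a box, and it is empty unless the trace contains at least $t$ correctors. By \eqref{eq:corr} and \eqref{eq:box}, every grandchild $Y$ of $Z$ therefore satisfies $0\le\chi_Z(\tau(Y))\le3t$.

Finally, we choose signs from the top of $\cL$ down. Put $\varphi=0$ on $V$ and on its children. Once $\varphi(Z)$ is known, define $\chi$ on $M(Z)$ to be $\chi_Z$ if $\varphi(Z)\le0$, and $-\chi_Z$ otherwise. For each grandchild $Y$ of $Z$, set
\begin{equation}\label{eq:phi}
\varphi(Y)=\varphi(Z)+\chi(\tau(Y)).
\end{equation}
By induction, $|\varphi|\le3t$ throughout $\cL$. The bounds \eqref{eq:box} and \eqref{eq:simple} hold for $\chi$ as well.

\subsection{Analysis for Small Cuts}\label{sec:small}

All correctors of $Z$ have the same color, so we first check that a small cut contains few of them.

\begin{lemma}\label{lem:fewcorr}
Let $Z\in\cL$, and let $S$ have $j\ge1$ transitions. If $|\delta_Z(S)\setminus C(Z)|\le K$, then $|\delta(S)\cap C(Z)|=O(jt)$.
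\end{lemma}
\begin{proof}
Use the chain from Step~2, with $X_0=\emptyset$ and $X_{m+1}=Z$, and put $P_a=X_{a+1}\setminus X_a$ for $0\le a\le m$. No chord of $C(Z)$ lies in any $P_a$ or $Y_a$. By Lemma~\ref{lem:noncross}, $X_a$ is the only set of the chain that splits $Y_a$, and so $Y_a\subseteq P_{a-1}\cup P_a$.

Call an index $a$ \emph{clean} if $1\le a<m$ and no transition of $S$ lies in $Y_a$, in $P_a$ or in $Y_{a+1}$. At most $3j+2$ of the indices $0,\dots,m$ are not clean.

We claim that $S$ does not split $Y_a\cup P_a\cup Y_{a+1}$ when $a$ is clean. By solidity it splits neither $Y_a$ nor $Y_{a+1}$, and after complementing we may assume $S\cap Y_{a+1}=\emptyset$. Put
\[ U=\begin{cases}S\cap P_a&\text{if }S\cap Y_a=\emptyset,\\ X_a\cup(S\cap P_a)&\text{if }Y_a\subseteq S.\end{cases} \]
Then $\delta_Z(U)\subseteq\delta_Z(X_a)\cup\delta_Z(X_{a+1})\cup\delta_{P_a}(S)$. This union has at most $3K$ edges, and its path edges lie in $Y_a$ or $Y_{a+1}$. But $U$ does not split $Y_a$ and it misses $Y_{a+1}$. As $Z$ is solid, $U$ is empty. Since $X_a\ne\emptyset$, the first case must apply, and the claim follows.

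Now take a corrector in $\delta(S)$, joining $P_a$ to $P_b$ with $a<b$. By the claim, some index $c$ with $a\le c\le b$ is not clean, and the corrector belongs to $\delta(X_c)$ or $\delta(X_{c+1})$. By \eqref{eq:corr} there are at most $4t(3j+2)$ such correctors.
\end{proof}

Parts (a) and (b) of Theorem~\ref{thm:chord} are the case $Z^*=V$ of the next lemma.

\begin{lemma}\label{lem:small}
Let $Z^*\in\cL$, and let $S$ have $j\ge1$ transitions and $d_{Z^*}(S)\le K$. Then
\[ |\chi(\delta_{Z^*}(S))|=O(j^7t)\qquad\text{and}\qquad|\chi(\delta_{Z^*}(S))|\le d_{Z^*}(S)/2+O(j^2t). \]
\end{lemma}
\begin{proof}
Call a member $Z\subseteq Z^*$ of $\cL$ \emph{active} if a transition of $S$ lies in it. By solidity, $S$ splits no other member contained in $Z^*$. So we must bound the sum of $\chi(\delta(S)\cap M(Z))$ over the active zones. These form a tree with at most $j$ leaves.

An active zone $Z$ is \emph{quiet} if all transitions lying in $Z$ lie in one child. An active zone that is not quiet either has two active children or is the smallest member of $\cL$ in which some transition lies. There are at most $2j$ such zones. We can therefore partition the active zones into at most $2j$ paths $Z_0\supset Z_1\supset\dots\supset Z_\ell$ of the tree, in each of which all zones but the last are quiet.

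\begin{claim}\label{clm:path}
After omitting at most four zones from such a path, the sum of $\chi(\delta(S)\cap M(Z_i))$ over the others has absolute value at most $12t$.
\end{claim}
\begin{proof}
The set $S$ is a $(Z_i,Z_{i'})$-cut whenever $i<i'$. Let $h$ be the least index such that $S$ splits $T(Z_h)$, or $\ell+1$ if there is none. By Lemma~\ref{lem:extend}, $S$ splits $T(Z_i)$ for all $i\ge h$. For $i<\ell$, the ends of all chords of $M(Z_i)$ belong to
\[ O_i=(Z_i\setminus Z_{i+1})\cup T(Z_{i+1}). \]
If $i\le h-2$, then $S$ does not split $O_i$ by Lemma~\ref{lem:extend}, and $Z_i$ contributes nothing.

Suppose that $h+1\le i\le\ell-2$. Then $S$ is a $(Z_{i-1},Z_{i+2})$-cut that splits $T(Z_{i-1})$, so Step~2 fixed a cut $X=X_{Z_{i+2}}$. Both $S$ and $X$ are $(Z_{i+1},Z_{i+2})$-cuts, and both split $T(Z_{i+1})$ by Lemma~\ref{lem:extend}. By Lemma~\ref{lem:unique} they agree on $T(Z_{i+1})$, after complementing one of them if necessary. By Lemma~\ref{lem:extend} they then agree on $O_i$. Hence $\delta(S)\cap M(Z_i)=\tau(Z_{i+2})$, and \eqref{eq:phi} gives
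\[ \chi(\delta(S)\cap M(Z_i))=\varphi(Z_{i+2})-\varphi(Z_i). \]
These terms telescope to at most four values of $\varphi$. We omit the indices $h-1$, $h$, $\ell-1$ and $\ell$.
\end{proof}

Call the omitted zones \emph{exceptional}. There are at most $8j$ of them, and the other active zones contribute $O(jt)$ in total. By Lemma~\ref{lem:fewcorr}, the correctors of the exceptional zones contribute $O(j^2t)$.

For an exceptional zone $Z$, let $A_Z=(\delta(S)\cap M(Z))\setminus C(Z)$. Lemma~\ref{lem:windows}(ii) covers $A_Z$ by $r_Z\le1+p_Z+2q_Z$ windows of level~$1$, where $p_Z$ and $q_Z$ are the counts in that lemma. We have
\[ \sum_{Z\text{ exceptional}}r_Z=O(j). \]
Indeed, each of the $j+1$ runs is counted by at most one $q_Z$. A child counted by $p_Z$ either is active, or contains an end of a transition that lies in $Z$ but in no child. The exceptional zones have at most $9j$ active children in total, and the second case occurs at most $2j$ times.

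For the first bound, apply inclusion--exclusion to the cover of $A_Z$. Since a chord is in at most five windows, there are $O(r_Z^5)$ nonzero terms. Each is $\pm\chi(\delta(S)\cap I)$ for an intersection $I$ of windows. The set $\delta(S)\cap I$ is a disjoint union of at most $(j+1)^2$ boxes, indexed by pairs of runs. By \eqref{eq:box}, $|\chi(A_Z)|=O(r_Z^5j^2t)$, and these bounds sum to $O(j^7t)$.

For the second bound, assign each chord of $A_Z$ to the first window of the cover that contains it. This partitions $A_Z$ into at most $r_Z$ sets, each of which is $(4j+3)$-simple. By \eqref{eq:simple}, $|\chi(A_Z)|\le|A_Z|/2+O(r_Zj\log k)$. These bounds sum to at most $d_{Z^*}(S)/2+O(j^2\log k)$.
\end{proof}

\subsection{Extending the Analysis to Large Cuts}\label{sec:large}

\begin{lemma}\label{lem:large}
If $S$ has at most $k$ transitions and $d(S)>K$, then $\delta(S)$ contains at least $2k$ chords of each color.
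\end{lemma}
\begin{proof}
Suppose not. For a window $W$ of level $i$, the set $A=W\cap\delta(S)$ is $k$-simple, so \eqref{eq:simple} gives $|\chi(A)|\le|A|/2+O(i^3k^2\log k)$. If $|A|\ge\theta_i$, each color would appear at least $|A|/8\ge2k$ times in $A$. Therefore
\begin{equation}\label{eq:light}
|W\cap\delta(S)|<\theta_i\qquad\text{for every window $W$ of level $i$.}
\end{equation}
Call an instance $(Y,F)$ of level $i$ \emph{heavy} if
\[ d_Y(S)>K_i/3\qquad\text{and}\qquad|\delta_Y(S)\setminus F|\le4k\theta_i. \]
We show that there is a heavy instance at every level, which is impossible in a finite graph.

\smallskip\noindent\emph{Level $1$.}
Let $Z$ be a minimal member of $\cL$ with $d_Z(S)\ge\theta_1$. If $d_Z(S)\le K$, the second bound of Lemma~\ref{lem:small} gives at least $\theta_1/4-O(k^2t)\ge2k$ chords of each color. So $d_Z(S)>K$.

By Lemma~\ref{lem:fewcorr}, either more than $K$ edges of $\delta_Z(S)$ are outside $C(Z)$, or all but $O(kt)$ are. In both cases more than $K/2$ are. Let $(Y,F)$ be the instance given by $Z$. Since the chords form a matching, each of these edges lies in $Y$ unless it is one of the at most $k$ transitions. Hence $d_Y(S)>K_1/3$.

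Every child of $Z$ contains fewer than $\theta_1$ edges of $\delta(S)$. By solidity, at most $k$ children contain any. So $|\delta_Y(S)\setminus F|\le k+k\theta_1$, and the instance is heavy.

\smallskip\noindent\emph{From level $i$ to level $i+1$.}
Let $(Y,F)$ be a heavy instance of level $i$. It was refined in Step~3. In the laminar family built there, let $Z'$ be a minimal member with $d_{Z'}(S)\ge3\theta_{i+1}$. One exists because $d_Y(S)>K_i/3\ge3\theta_{i+1}$. Let $F'=F\cap M'(Z')$. As before, $S$ splits at most $k$ children of $Z'$, and so
\[ |\delta_{Z'}(S)\setminus F'|\le4k\theta_i+3k\theta_{i+1}\le4k\theta_{i+1}. \]

It remains to show that $d_{Z'}(S)>K_{i+1}/3$. Suppose first that $d_{Z'}(S)\le K_i/3$. Then Step~3 fixed a set $X_\pi$ that agrees with $S$ on $T(Z')$. The set $U=(S\triangle X_\pi)\cap Z'$ contains no terminal of $Z'$, so
\[ \delta(U)=\delta_{Z'}(S)\triangle\delta_{Z'}(X_\pi). \]
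In particular, $d(U)\le K_i$ in the whole graph, and $U$ has at most $2k$ transitions. Apply Lemma~\ref{lem:windows}(ii) to the round that produced $(Y,F)$. It shows that $F\cap\delta(U)$ is covered by $8k+3$ windows of level $i$. Moreover, $F\cap\delta_{Z'}(X_\pi)$ is contained in one window of level $i+1$. By \eqref{eq:light},
\[ d_{Z'}(S)\le4k\theta_i+(8k+3)\theta_i+\theta_{i+1}<3\theta_{i+1}, \]
contrary to the choice of $Z'$.

Suppose next that $K_i/3<d_{Z'}(S)\le K_{i+1}$. Then Lemma~\ref{lem:windows}(ii) covers $F'\cap\delta(S)$ by $4k+3$ windows of level $i+1$. By \eqref{eq:light}, $d_{Z'}(S)\le(8k+3)\theta_{i+1}<K_i/3$, which is again a contradiction. Hence $d_{Z'}(S)>K_{i+1}$, and $(Z',F')$ is heavy.
\end{proof}

This completes the proof of Theorem~\ref{thm:chord}.

\subsection{Constructing the Splitting}\label{sec:full}

We now return to $k$-edge-connected graphs. The next lemma implies Theorem~\ref{thm:disc}, which is trivial for bounded $k$.

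\begin{lemma}\label{lem:halve}
For all sufficiently large $k$, every $k$-edge-connected graph $G$ has a coloring $\chi$ such that the following holds for every cut, where $\alpha=|\delta(S)|/k$. We have $|\chi(\delta(S))|=O(\alpha^7\log^4k)$, and if $\alpha\ge16$, then each color appears at least $2k$ times in $\delta(S)$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:reserve} with $s=\lceil c_2\log^4k\rceil$, for a large constant $c_2$. Color $Q_1$ with $1$ and $Q_2$ with $-1$. In the vertex order, replace each vertex $v$ by $\deg(v)$ consecutive copies, and attach the edges outside $Q_1\cup Q_2$ to distinct copies. These edges are now the chords of a chord graph, and we color them by Theorem~\ref{thm:chord}.

A cut of $G$ with $j$ transitions becomes a set with $j$ transitions in the chord graph, and Lemma~\ref{lem:reserve} gives $j\le c_1\alpha$. If $\alpha\le\sqrt k$, then part (a) of Theorem~\ref{thm:chord} applies, and the reserved edges change the discrepancy by at most $2c_1s\alpha$. If $\alpha>\sqrt k$, then $|\delta(S)|\le\alpha^3$. The first statement follows.

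Let $\alpha\ge16$. If $j\ge2k/s$, then $Q_1$ and $Q_2$ each contain at least $2k$ edges of the cut. Otherwise $j\le k$, and we are done unless the cut falls under part (b). In that case it has $m\ge(1-2c_1s/k)\alpha k\ge0.9\alpha k$ chords. Also $j^2\le2c_1\alpha k/s$. For $c_2$ large enough, part (b) bounds the discrepancy of these chords by $m/2+\alpha k/10$. So each color appears at least $m/4-\alpha k/20\ge2k$ times.
\end{proof}

Consequently, for some constant $c$ and all large $k$, every $k$-edge-connected graph splits into two spanning subgraphs, each of which contains at least
\begin{equation}\label{eq:half}
\tfrac12\min\{|\delta(S)|,4k\}-c\log^4k
\end{equation}
edges of every cut $\delta(S)$. We obtain unequal shares by halving repeatedly.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bound on $f(a,a)$ is immediate from \eqref{eq:half}. For the general bound, fix a large constant $k_*$, and then a constant $c_3$ that is large in terms of $k_*$. Put $\ell=\lceil c_3\log^52a\rceil$ and $k=a+b+2\ell$, and let $G$ be $k$-edge-connected. Define
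\[ k_i=k/2^i,\qquad e_i=4c\log^4k_i,\qquad\beta(S)=\min\{|\delta(S)|/k,\,3\}, \]
where $\delta$ refers to $G$. Let $m\ge1$ be the least index with $k_m<k_*$.

Starting from $G_0=G$, we split $G_{i-1}$ into $G_i$ and $G_i'$ for $i=1,\dots,m$. We maintain that each of $G_i$ and $G_i'$ has
\begin{itemize}
\item at least $\beta(S)k_i-e_i$ edges in every cut $\delta(S)$, and
\item at most $\beta(S)k_i+e_i$ edges in every cut with $|\delta(S)|\le3k$.
\end{itemize}
Both properties hold for $G_0$. If they hold for $G_i$ with $i<m$, then $e_i\le k_i/10$, so $G_i$ is $\kappa$-edge-connected for $\kappa=\lceil0.9k_i\rceil$. Also $4\kappa\ge3k_i+e_i$. Splitting $G_i$ by \eqref{eq:half}, with $\kappa$ in place of $k$, gives both properties for $i+1$ with error at most
\[ e_i/2+c\log^4k_i=3c\log^4k_i\le e_{i+1}. \]

Let $p$ be the least multiple of $k_m$ with $p\ge a+\ell$. Then $p\le a+\ell+k_*$, and $p\le k/2$ because $a\le b$. Write $p=\sum_{i\in I}k_i$ with $I\subseteq\{1,\dots,m\}$, and let $H=\bigcup_{i\in I}G_i'$. The total error $e=\sum_{i\in I}e_i$ is $O(\log^5p)$, so $e+k_*\le\ell$ by the choice of $c_3$.

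The graph $H$ has at least $p-e\ge a$ edges in every cut. If $|\delta(S)|\le3k$, then $G-H$ has at least
\[ \beta(S)(k-p)-e\ge k-p-e\ge b \]
edges in $\delta(S)$. Finally, either $I=\{1\}$ or $1\notin I$, so $G-H$ contains $G_1$ or $G_1'$. If $|\delta(S)|>3k$, it therefore has at least $3k/2-e_1\ge b$ edges in $\delta(S)$. Thus $H$ is $a$-edge-connected and $G-H$ is $b$-edge-connected.
\end{proof}

\appendix
\section{Lemmas Derived from Prior Work}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:reserve}]
We first show that a $\kappa$-edge-connected graph with $\kappa\ge4c_0r$ has an $r$-edge-connected spanning subgraph that is $(2c_0r/\kappa)$-thin. Remove $r$ spanning trees one after another, each of them $(2c_0/\kappa)$-thin in the original graph. At least half of every cut remains throughout, so Theorem~\ref{thm:thin} always supplies the next tree. The union of the trees is the required subgraph.

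Put $r_1=2c_0s$, $r_2=4c_0r_1$ and $c_1=32c_0^3$. Let $Q$ be an $r_2$-edge-connected spanning subgraph that is $(c_1s/k)$-thin in $G$. Let $Q_1$ be an $r_1$-edge-connected spanning subgraph that is $\frac12$-thin in $Q$, and put $Q_2=Q\setminus Q_1$. Then $Q_2$ has at least as many edges as $Q_1$ in every cut.

Take a spanning tree that is $\frac1{2s}$-thin in $Q_1$, and order the vertices by their first visit in a depth-first traversal of it. The traversal uses each tree edge twice. A set with $j$ transitions therefore cuts at least $j/2$ tree edges, and so at least $sj$ edges of $Q_1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
For $x\in[-1,1]^E$ and $W\in\mathcal W$, define
\[ \Phi_W(x)=\sum_{A\subseteq W}\ \sum_{\sigma=\pm1}w_{A,\sigma}(x),\qquad w_{A,\sigma}(x)=\mu_W(A)\exp\Bigl(\frac1{\lambda_W}\sum_{e\in A}\bigl(\sigma x_e-\tfrac12x_e^2\bigr)\Bigr). \]
Call $e$ \emph{free} if $|x_e|<1$. Let $m_W$ be the number of free elements of $W$, and call $W$ \emph{protected} if $m_W\ge\lambda_W$. We start at $x=0$ and maintain
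\begin{equation}\label{eq:inv}
x(W)=0\quad\text{and}\quad\Phi_W(x)\le2
\end{equation}
for all protected sets.

In each phase, consider the points of $[-1,1]^E$ that agree with the current point on its non-free coordinates and satisfy \eqref{eq:inv} for the currently protected sets. Move to a point $x$ of this compact set with maximum Euclidean norm. We claim that the number of free elements decreases, unless it is already zero.

Suppose that it does not. Fix a protected set $W$, and consider the free coordinates that belong to some set in the support of $\mu_W$. On these coordinates the Hessian of $\Phi_W$ at $x$ is $\lambda_W^{-2}P-\lambda_W^{-1}\Delta$. Here $\Delta$ is diagonal, with $\Delta_{ee}=\sum_{A\ni e}\sum_\sigma w_{A,\sigma}>0$, and
\[ P=\sum_{A,\sigma}w_{A,\sigma}v_{A,\sigma}v_{A,\sigma}^{\mathsf T},\qquad v_{A,\sigma}(e)=\begin{cases}\sigma-x_e&\text{if }e\in A,\\0&\text{otherwise.}\end{cases} \]
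The positive semidefinite matrix $\Delta^{-1/2}P\Delta^{-1/2}$ has trace at most $4m_W$. So at most $4m_W/\lambda_W$ of its eigenvalues are at least $\lambda_W$, and the Hessian is negative definite on a subspace of codimension at most $4m_W/\lambda_W$.

We seek a direction $u$ supported on the free coordinates. For each protected $W$, we require that $u(W)=0$, that $\nabla\Phi_W(x)\cdot u=0$, and that the restriction of $u$ belongs to the subspace above. These are at most $\sum_W6m_W/\lambda_W$ linear conditions, which by hypothesis is less than the number of free elements. So there is a solution $u\ne0$, and we may assume $x\cdot u\ge0$.

Along $u$, each $\Phi_W$ with $W$ protected is either constant or has a strict local maximum at $x$. For small $\varepsilon>0$, the point $x+\varepsilon u$ is therefore feasible and has larger norm. This contradiction proves the claim.

The process thus ends at a coloring $\chi$. At the first moment when $W$ is not protected, \eqref{eq:inv} still holds for $W$, and so $|x(A)|\le|A|/2+\lambda_W\ln(2/\mu_W(A))$ for every $A$ in the support of $\mu_W$. After that moment, fewer than $\lambda_W$ coordinates of $W$ change, each by at most $2$ in total. Both bounds follow.
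\end{proof}

\end{document}
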